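\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\J}{\mathbb{J}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\hdim}{\dim_{\mathrm H}}
\newcommand{\T}{\mathsf{T}}

\begin{document}

\title{The devil's staircase of interacting\\ Fibonacci Hamiltonians}
\author{Claude}
\date{Autonomous unpublished manuscript}
\setcounter{tocdepth}{1}
\maketitle

\begin{abstract}
We study spinless fermions on the tridiagonal Fibonacci chain with a finite-range many-body interaction. For every aperiodic diagonal or off-diagonal model, and for almost every tridiagonal one, we prove that all spectral gaps survive simultaneously under a sufficiently weak interaction of either sign, and that no new gap opens. The ground state density is a continuous function of the chemical potential. It increases only on a Cantor set of Hausdorff dimension strictly between zero and one. The local dimension of this set is that of a noninteracting Fibonacci spectrum with a renormalized Fricke--Vogt invariant.

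\vspace{2mm}
2020 Mathematics Subject Classification: 47B36, 82B44, 82B28, 37D30.

\vspace{2mm}
Keywords: Fibonacci Hamiltonians, interacting fermions, trace maps, renormalization, Cantor spectrum.
\end{abstract}

\tableofcontents

\section{Introduction}

The operators introduced in \cite{KKT,OPRSS} are now well understood. The spectrum of the diagonal Fibonacci model is a Cantor set of zero measure \cite{Suto}, the trace map is hyperbolic \cite{Cas,DG,Can}, and all gaps allowed by gap labelling are open \cite{DGY}. Yessen \cite{Y} treated the tridiagonal model, where the local dimension of the spectrum varies with the Fricke--Vogt invariant. His transversality conjecture was proved in \cite{FTY}. These results describe particles that do not interact. Does the Cantor structure persist when they do?

For an interacting system the integrated density of states is replaced by the ground state density, viewed as a function of the chemical potential, and gaps become plateaus of this function. A gap is stable under interactions that are small in terms of its width \cite{DS,Has}. At a fixed interaction strength this covers only finitely many gaps. Mastropietro \cite{M1,M2} proved that infinitely many gaps persist for weak quasi-periodic potentials with rapidly decaying Fourier coefficients. His expansion about plane waves does not apply to the Fibonacci potential, whose coefficients decay like $1/n$.

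For the Fibonacci chain we know only of nonrigorous work on this question. Vidal, Mouhanna and Giamarchi \cite{VMG1,VMG2} treated the potential perturbatively and found, at some fillings, a metal--insulator transition exactly at zero interaction. They asked whether this remains true beyond perturbation theory. Hida \cite{Hida} and Vieira \cite{Vie} studied strongly modulated spin chains by approximate decimation. We prove that at a fixed modulation, weak or strong, the whole staircase is stable under small interactions of either sign.

The main difficulty is that an interacting chain has no $2\times2$ transfer matrices. We construct a renormalization map on a space of interacting models which induces the trace map on the noninteracting ones, and we show that it contracts the interaction. Suppose that a block of length $L$ has energy scale $\theta$. The Pauli principle and the constancy of the Wronskian multiply the interaction by $O(L\theta)$. Because the transfer matrices do not commute, $L\theta\to0$. In physical terms, the dynamical exponent exceeds one. The corresponding scaling argument at the Aubry--Andr\'e critical point is due to Gon\c{c}alves et al.\ \cite{GPACR}. For a single integration step we use the standard tools of constructive fermionic theory \cite{GK,Sal,SW,PS}. For the dynamics we use the partially hyperbolic picture of \cite{Y,Y2}.

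\section{The model and main results}

\subsection{The model}

Let $\Omega\subset\{a,b\}^{\Z}$ be the hull of the Fibonacci substitution $S:a\mapsto ab,\ b\mapsto a$. Put $p(a)=1$, $q(a)=0$, $p(b)=\mf p>0$ and $q(b)=\mf q\in\R$. The tridiagonal Fibonacci Hamiltonian is
\[
(H_\omega u)_x=p(\omega_x)u_{x-1}+p(\omega_{x+1})u_{x+1}+q(\omega_x)u_x .
\]
We denote its spectrum by $\Sigma_0$ and its integrated density of states by $\mathcal N$. We assume throughout that the Fricke--Vogt invariant is positive on the spectrum:
\begin{equation}\label{hyp}
V_0(E):=\frac{E\mf q(\mf p^2-1)+\mf q^2+(\mf p^2-1)^2}{4\mf p^2}>0\qquad(E\in\Sigma_0).
\end{equation}
This holds for every diagonal model ($\mf p=1$, $\mf q\ne0$) and every off-diagonal model ($\mf p\neq1$, $\mf q=0$). It holds for almost every $(\mf p,\mf q)$ by \cite[Section 3.2]{Y}. The set $\Sigma_0$ is a Cantor set \cite{Y}, and it is the support of the nonatomic measure $d\mathcal N$.

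It is convenient to use the substitution
\[
\tau:\ a\mapsto ababa,\quad b\mapsto aba,
\]
which is conjugate to $S^3$. Let $\mathsf R_k$ be the ring carrying the cyclic word $\tau^k(a)$, that is, the usual periodic approximant $S^{3k}(a)$. Since $aa$ occurs in $\Omega$, so does every subword of the ring of length at most $|\mathsf R_k|$. On the fermionic Fock space over $\mathsf R_k$, with $\mathbf n_x=\mathbf c_x^*\mathbf c_x$, define
\[
\mathbf H_k(\mu,U)=\sum_{x\in\mathsf R_k}\Big(p(\omega_x)(\mathbf c_{x-1}^*\mathbf c_x+\mathbf c_x^*\mathbf c_{x-1})+(q(\omega_x)-\mu)\mathbf n_x+U\mathbf P_x\Big).
\]
Here $\mathbf P_x$ is a self-adjoint, number-conserving polynomial in the operators $\mathbf c_{x+j},\mathbf c_{x+j}^*$ with $|j|\le R_0$. Its coefficients are real and depend only on the word $\omega_{x-R_0}\cdots\omega_{x+R_0}$. The choice $\mathbf P_x=\mathbf n_x\mathbf n_{x+1}$ gives the model of \cite{VMG1}. By the Jordan--Wigner transformation, Fibonacci XXZ chains are also included.

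The ground state energy per site is
\[
e_U(\mu)=\lim_{k\to\infty}|\mathsf R_k|^{-1}\min\operatorname{spec}\mathbf H_k(\mu,U).
\]
The limit exists because cutting the ring into blocks $\tau^j(a),\tau^j(b)$ changes the energy by $O(1)$ per block, and the block frequencies converge. The function $e_U$ is concave. The \emph{density} $\rho_U$ is minus its right derivative, so $\rho_0=\mathcal N$. We let $\Sigma_U$ be the set of $\mu$ in no neighborhood of which $\rho_U$ is constant.

\subsection{Main results}

\begin{thm}\label{thm1}
Assume \eqref{hyp}. There are $U_0>0$ and a continuous function $(E,U)\mapsto\mu_U(E)$ on $\Sigma_0\times[-U_0,U_0]$, with $\mu_0(E)=E$, such that the following holds for $|U|\le U_0$.
\begin{enumerate}[i.]
\item The map $\mu_U$ is an increasing homeomorphism of $\Sigma_0$ onto $\Sigma_U$, and
\[
\rho_U(\mu_U(E))=\mathcal N(E).
\]
Thus $\Sigma_U$ is a Cantor set, $\rho_U$ is continuous, and $\rho_U$ has plateaus at exactly the same heights as $\mathcal N$.
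\item Let $\Delta$ be a compact interval disjoint from $\Sigma_U$. For each large $k$, all ground states of $\mathbf H_k(\mu,U)$, $\mu\in\Delta$, have the same particle number.
\end{enumerate}
\end{thm}

\begin{rem}
One number $U_0$ serves all gaps, however narrow. For the diagonal model, \cite[Theorem 1.3]{DGY} then shows that the plateau heights are exactly $1$ and the fractional parts of $n(1+\sqrt5)/2$, $n\in\Z$. Every gap label is therefore realized in the interacting system, for every $\mf q\ne0$.
\end{rem}

For $V>0$ let $d(V)$ be the Hausdorff dimension of the spectrum of the noninteracting diagonal model with $\mf q=2\sqrt V$. This is a continuous function with values in $(0,1)$ \cite{Can,DGY}. Write $\hdim^{\loc}(A,\mu)=\lim_{r\downarrow0}\hdim(A\cap(\mu-r,\mu+r))$.

\begin{thm}\label{thm2}
For $U_0$ small enough and $|U|\le U_0$, the following holds.
\begin{enumerate}[i.]
\item There is a continuous function $V_U:\Sigma_U\to(0,\infty)$ with $V_U(\mu_U(E))=V_0(E)+O(U)$ such that
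\[
\hdim^{\loc}(\Sigma_U,\mu)=d(V_U(\mu))\qquad(\mu\in\Sigma_U).
\]
\item We have $0<\hdim\Sigma_U<1$, and this dimension is continuous in $U$. In particular, $\Sigma_U$ has zero Lebesgue measure and $\rho_U$ is singular continuous.
\end{enumerate}
\end{thm}

\section{Proof of main results}

We first fix the correspondence between tridiagonal operators and transfer matrices. For $A\in SL(2,\C)$ with $A^{12}\ne0$, put
\[
Q_A(u,u')=(A^{11}u^2-2uu'+A^{22}u'^2)/A^{12}.
\]
Every quadratic form with a nonzero mixed term equals $Q_A$ for exactly one $A$. Given matrices $A_x$, let $D$ be the symmetric tridiagonal matrix of the form $\sum_xQ_{A_x}(u_{x-1},u_x)$. Then $Du=\phi$ if and only if $u_x$ is the first coordinate of a vector $y_x\in\C^2$ satisfying
\begin{equation}\label{rec}
y_{x+1}=A_{x+1}(y_x-\phi_xe_2).
\end{equation}
The second coordinate of $y_x$ is $(A_x^{22}u_x-u_{x-1})/A_x^{12}$.

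Let $\J=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$, so that $\J e_1=e_2$ and $T^{-1}\J=\J T^\T$ for $T\in SL(2,\C)$. Direct differentiation gives, for symmetric $W$,
\begin{equation}\label{var}
\delta A=A\J W\quad\Longrightarrow\quad \delta Q_A(u,u')=y^\T Wy,
\end{equation}
where $y$ is the vector such that $y$ and $Ay$ have first coordinates $u$ and $u'$.

For a pair $A=(A_a,A_b)$ and a word $v=v_1\cdots v_n$, put $A_v=A_{v_n}\cdots A_{v_1}$. The \emph{character} of the pair is $\xi=\frac12(\tr A_a,\tr A_b,\tr A_a^{-1}A_b)$. The forms
\begin{equation}\label{bare}
2p(c)uu'+q(c)u'^2-\tfrac12(\mu+i\nu)(u^2+u'^2),\qquad c\in\{a,b\},
\end{equation}
give $D=H_\omega-\mu-i\nu$. At $\nu=0$ their character is
\[
\gamma(\mu)=\Big(\frac\mu2,\frac{\mu-\mf q}{2\mf p},\frac{1+\mf p^2}{2\mf p}\Big).
\]
Let $f(x,y,z)=(2xy-z,x,y)$ be the trace map and $I=x^2+y^2+z^2-2xyz-1$ its invariant. Then $I\circ\gamma=V_0$. Put $S_V=\{I=V\}$, and let $K^+\subset\R^3$ be the set of points with bounded forward orbit. We use the following known facts.

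\begin{enumerate}[({T}1)]
\item The pair $(A_{\tau(a)},A_{\tau(b)})$ has character $f^3(\xi)$. A point with $I(\xi)>0$ is the character of a real pair, which can be chosen locally analytically in $\xi$. The two matrices have no common complex eigenvector. Any two such pairs are conjugate by a real matrix, unique up to a scalar \cite{Gol}.

\item For $V>0$, the set $\Lambda_V\subset S_V$ of points with bounded full orbit is a Cantor set and a locally maximal transitive hyperbolic set. Its stable manifolds fill $K^+\cap S_V$ \cite{Cas,DG,Can}. Over $\bigcup_V\Lambda_V$ there is a continuous invariant splitting $E^u\oplus E^s\oplus E^c$, with $E^c$ transversal to $S_V$ \cite{Y2}. A $C^1$ arc in $S_V$ transversal to the stable manifolds meets $K^+$ in a set of local dimension $d(V)$ \cite{PT,DGY}.

\item If a real pair has character outside $K^+$, its cocycle over $\Omega$ is uniformly hyperbolic. Indeed, the traces along $S^n(a)$ then grow exponentially in the word length \cite{Rob}, so the Lyapunov exponent is positive, and locally constant cocycles over $\Omega$ are uniform \cite{DL}. In this case $D$ is invertible on $\ell^2$, uniformly in $\omega$ and locally uniformly in the pair. In particular, $K^+$ is closed.

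\item We have $\Sigma_0=\gamma^{-1}(K^+)$ \cite{Y}, and $\gamma$ is transversal to the center-stable manifolds (\cite{DGY}, \cite[Theorem 2.1]{FTY}). Hence for $E\in\Sigma_0$ the points $f^n(\gamma(E))$ approach $\Lambda_{V_0(E)}$, and the directions of $(f^n\circ\gamma)'(E)$ approach $E^u$.
\end{enumerate}

We work near one energy $E_*\in\Sigma_0$ at a time. Put $\Lambda=\Lambda_{V_0(E_*)}$, and let $O_\eta$ be its open $\eta$-neighborhood in $\R^3$. Any pair as in (T1) can be conjugated so that $A_a^{12}A_b^{12}\ne0$. Since $\Lambda$ is totally disconnected, such pairs can be chosen analytically in $\xi$ on a neighborhood of $\overline{O_{\eta_0}}$, for some small $\eta_0>0$. We call these pairs, and their conjugates by $\operatorname{diag}(1,-1)$, \emph{normal}. Every real pair with character in $O_{\eta_0}$ is conjugate to exactly one normal pair by a matrix in $SL(2,\R)$. That matrix is unique up to sign and locally analytic in the pair.

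\subsection{Proof of Theorem \ref{thm1}}

The central result is Proposition \ref{step}, which provides the renormalization map. We iterate this map until the character leaves a neighborhood of $\Lambda$. If that happens, $\mu$ lies in a plateau. The remaining values of $\mu$ will be matched with the points of $\Sigma_0$.

\subsubsection{Transfer matrices inside a block}

Let $A$ be a real pair with character $\xi$. Suppose $g_j\in SL(2,\R)$ is such that the matrices $g_j^{-1}A_{\tau^j(c)}g_j$ form a normal pair. For $\tau^j(c)=c_1\cdots c_n$ and a nonzero pair $W=(W_a,W_b)$ of real positive semidefinite matrices, put
\[
T_x=A_{c_1\cdots c_x}g_j,\qquad W_c^{(j)}=\sum_{x=0}^{n-1}T_x^\T W_{c_{x+1}}T_x,\qquad \lambda_j(W)=\tr\big(W_a^{(j)}+W_b^{(j)}\big).
\]
The operation composes: $W^{(j+i)}$ is obtained from $W^{(j)}$ by applying $i$ steps to the $j$th normal pair.

\begin{lem}\label{blocks}
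There are constants $C_0,\sigma$ with the following properties.
\begin{enumerate}[i.]
\item If $j\ge2$ and $f^{3j-6}(\xi),f^{3j}(\xi)\in O_{\eta_0}$, then $W^{(j)}_c\ge2\lambda_j(W)/C_0$.
\item Let $A$ be normal, $\xi\in\Lambda$ and $W=(1,1)$. Then, uniformly in $A$,
\[
|\tau^j(a)|/\lambda_j\to0,\qquad \max_x\|T_x\|^2/\lambda_j\to0\qquad(j\to\infty).
\]
\item For $A$ as in ii, $\|T_x\|\le C|\tau^j(a)|^\sigma$, and $\|A_v\|\le C|v|^\sigma$ for every word $v$ occurring in $\Omega$.
\end{enumerate}
\end{lem}

\begin{proof}
i. By composition and compactness, it suffices to show that $W^{(2)}_c$ is positive definite. The word $\tau^2(c)$ contains both return words $a,ab$ of the letter $a$, and both return words $ba,baa$ of the letter $b$. Each of these pairs generates the free group. Choose $c'$ with $W_{c'}\ne0$. A null vector of $W_c^{(2)}$ would be carried into $\ker W_{c'}$ at every occurrence of $c'$. This line would then be invariant under $A_a$ and $A_b$, contrary to (T1).

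ii. Minkowski's inequality says that $\sqrt{\det}$ is superadditive on positive definite $2\times2$ matrices, with equality only for proportional summands. Apply it to the sum expressing $W_c^{(j+2)}$ through $W^{(j)}$. The summands belonging to the letter $a$ have equal determinants, so in the case of equality they coincide. Both return matrices of $a$ would then preserve a positive definite form, and hence commute. This contradicts (T1). By i and compactness, the inequality therefore gains a uniform factor greater than one. So $\min_c(\det W_c^{(j)})^{1/2}/|\tau^j(c)|$ grows exponentially, which gives the first limit.

By i, all summands in the same sum are comparable to $\lambda_j$ times the identity. Each is therefore at most $\vartheta W_c^{(j+2)}$, with a uniform $\vartheta<1$. Iteration gives $T_x^\T T_x\le C\vartheta^{j/2}W_c^{(j)}$, and the second limit follows.

iii. The matrices $g_i^{-1}g_{i+1}$ range over a compact set. Decomposing a prefix of $\tau^j(c)$ into substituted letters writes $T_x$ as a product of $O(j)$ bounded matrices. The same holds for $g_j$. Finally, $v$ is a subword of some $\tau^j(cc')$ with $j\le C\log(2|v|)$.
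\end{proof}

\subsubsection{Kernels and Gaussian integration}

Fix an integer $m>2\sigma+2$. Fix a smooth even function $\chi$ with values in $[0,1]$, supported in $(-1,1)$ and equal to $1$ on $[-\frac12,\frac12]$. Put $\chi_1(\nu)=\chi(\nu/2)$, so that $\chi\chi_1=\chi$. We use three kinds of objects. All depend on $\omega\in\Omega$ covariantly under shifts, and all norms include a supremum over $\omega$.

A \emph{symbol} is a matrix $\Pi(x,y;\nu)$, $x,y\in\Z$, depending on a frequency $\nu\in[-2,2]$, or on a frequency in a specified subset. Its plain norm $\|\Pi\|$ is the supremum of the row and column sums of the $C^{m+2}$ norms of its entries.

A \emph{covariance} is a kernel $\Gamma(x,y;t)=\frac1{2\pi}\int e^{-i\nu t}\Gamma(x,y;\nu)\,d\nu$. Its plain norm is $\sup_\nu(1+\nu^2)\|\Gamma(\nu)\|_{\ell^2\to\ell^2}$ plus the supremum of the row and column sums of $\int|\Gamma(x,y;t)|\,dt$.

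An \emph{interaction} is a Grassmann series
\[
\Phi=\sum_{k\ge1}\int\Phi_k\,\bar\psi(x_1,t_1)\cdots\bar\psi(x_k,t_k)\,\psi(x_{k+1},t_{k+1})\cdots\psi(x_{2k},t_{2k}).
\]
Here $\Phi_k$ is a measure on $(\Z\times\R)^{2k}$, invariant under time translations and antisymmetric in each group of $k$ arguments. Let $|\Phi_k|$ be the supremum of its total variation when one argument is confined to a set $\{x\}\times[0,1)$. For $h\geq1$ the plain norm is $\|\Phi\|_h=\sum_kh^{2k}|\Phi_k|$.

An object is \emph{$R$-local} if it is supported on tuples of diameter at most $R$ and depends only on the letters within distance $R$ of the tuple. For covariances and interactions the diameter includes the time direction. In each case put
\[
\tn{X}=\inf\Big\{\sum_{R\ge1}R^m\|X^R\|:\ X=\sum_{R\geq1} X^R,\ X^R\text{ is $R$-local}\Big\}.
\]
We also use these norms with $m+1$ in place of $m$, and then write $\tn{\cdot}^+$.

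Symbols form a Banach algebra. Suppose a local symbol $\Pi$ is uniformly invertible on $\ell^2$. Then $\tn{\Pi^{-1}}$ is bounded in terms of these data. Indeed, for small $\epsilon$ the $n$th term of $\epsilon\Pi^*\sum_n(1-\epsilon\Pi\Pi^*)^n$ is $O(n)$-local and exponentially small, together with its derivatives. A symbol supported in $(-2,2)$ defines both a covariance and a quadratic interaction, with norms at most $C\tn\Pi$ and $Ch^2\tn\Pi$. To see this, cut its time kernel, which is $O(|t|^{-m-2})$ with all derivatives, by a smooth partition of unity of unit scale.

Our interactions are invariant under the anti-automorphism $\psi(x,t)\leftrightarrow\bar\psi(x,-t)$, and our covariances are symmetric in $x,y$. Except in Cauchy estimates and complex perturbations, their time kernels are real. The operations below preserve these properties. For a quadratic interaction with symbol $\Pi$ they say that $\Pi(\nu)^\T=\Pi(\nu)$ and $\Pi(-\nu)=\overline{\Pi(\nu)}$.

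We also work on the tori $\mathsf R_k\times\R/\beta\Z$, with antiperiodic fields and frequencies $\nu\in(2\Z+1)\pi/\beta$. There we use only plain norms. An $R$-local object can be transplanted to a torus with $|\mathsf R_k|,\beta\ge10R$, without increasing its plain norm. Let $[\Phi]$ be the sum of the transplants of all such terms in a decomposition of $\Phi$. Changing the decomposition changes $[\Phi]$ by $o(1)$ as $k,\beta\to\infty$.

Write $\Gamma*$ for Gaussian convolution with covariance $\Gamma$, and $\mathcal E_\Gamma$ for the corresponding truncated expectations with their constant terms dropped. The effective interaction is
\[
\W(\Gamma,\Phi)=\sum_{n\ge1}\frac{(-1)^{n-1}}{n!}\mathcal E_\Gamma(\Phi,\dots,\Phi).
\]
We shall once need the discontinuous covariance $\Gamma_\circ(x,y;t)=\delta_{xy}1_{t>0}\chi(t)$.

\begin{lem}\label{gauss}
For every $M$ there are $h_0,C$ such that, for $h\ge h_0$, $\tn\Gamma\le M$ and $\tn\Phi_h\le1/C$, the map $\W$ is holomorphic in $(\Gamma,\Phi)$ and
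\[
\tn{\W(\Gamma,\Phi)-\Phi}_{h/2}\le C\big(h^{-2}+\tn\Phi_h\big)\tn\Phi_h .
\]
The same holds with $\Gamma+\Gamma_\circ$ in place of $\Gamma$. It also holds in plain norms, uniformly on large tori, where $\Gamma*e^{-\Phi}$ is a nonzero multiple of $e^{-\W(\Gamma,\Phi)}$.
\end{lem}

\begin{proof}
By its Fourier representation, a covariance of plain norm $O(M)$ is a Gram matrix of vectors of norm at most $\delta=\delta(M)$. By \cite{PS}, the resulting determinant bound survives the time ordering in $\Gamma_\circ$. The tree expansion \cite{SW,PS} then gives the standard estimate
\begin{equation}\label{tree}
\|\mathcal E_\Gamma(\Phi^1,\dots,\Phi^n)\|_{h/2}\le n!\,C(M)^n\prod_i\|\Phi^i\|_{h/2+2\delta}.
\end{equation}
On a torus the constant terms obey the same bound times the volume. For $n=1$, contracting $j$ fields costs $\delta^j$, and $j\geq2$ in every term of $\mathcal E_\Gamma(\Phi)-\Phi$. Hence, for $h\ge4\delta$,
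\begin{equation}\label{tad}
\|\mathcal E_\Gamma(\Phi)-\Phi\|_{h/2}\le(2\delta/h)^2\|\Phi\|_h .
\end{equation}
This proves the statements in plain norms.

To insert the weights, decompose $\Phi$ and $\Gamma$ into local pieces. Expand multilinearly in $\Phi$ and telescope in $\Gamma$. Apply Cauchy's estimate in $z$ to the covariance $\sum_{R'<R}\Gamma^{R'}+z\Gamma^R$. It shows that adding $\Gamma^R$ changes a term by at most $C\|\Gamma^R\|$ times the right side of \eqref{tree} or \eqref{tad}. If the $i$th vertex is $R_i$-local, this change is a sum of connected graphs, and so is $2(nR+\sum_iR_i)$-local. Its weight is at most $(4n)^mR^m\prod_iR_i^m$. Summation completes the proof.
\end{proof}

\subsubsection{The renormalization map}

Let $\kappa>0$ be a small constant. A \emph{state} is a triple $\mf s=(A,w,\Phi)$. Here $A$ is a normal pair with character $\xi\in O_{\eta_0}$, and $\Phi$ is an interaction. The pair $w=(w_a,w_b)$ consists of complex symmetric $2\times2$ matrix functions on $[-2,2]$ satisfying $w(-\nu)=\overline{w(\nu)}$, $w(0)=0$ and
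\begin{equation}\label{state}
\partial_\nu w_c(0)=-iW_c,\quad \tr(W_a+W_b)=\kappa,\quad W_c\ge\frac\kappa{C_0},\quad\|\partial_\nu^2w_c\|_{C^{m+1}}\le\kappa^{3/2}.
\end{equation}
These conditions are convex. Let $D(\nu)$ be the tridiagonal symbol built from the matrices $A_c(\nu)=A_c\exp(\J w_c(\nu))$. By \eqref{var}, for small $\kappa$,
\begin{equation}\label{im}
-\nu^{-1}\operatorname{Im}D(\nu)\ge C^{-1}\qquad(0<|\nu|\le2).
\end{equation}
This holds on $\Z$ and on every ring, so $D(\nu)$ is invertible for $\nu\neq0$.

The state represents the Grassmann integral of $e^{-\Phi}$ with covariance $\chi D^{-1}$. On a torus this integral is finite-dimensional. For fixed $h$, call $\mf s$ \emph{zero-free} if there is $\delta>0$ such that, on all sufficiently large tori,
\[
\int e^{-\Psi}\,dP_{\chi D^{-1}}\ne0\quad\text{for every complex }\Psi\text{ with }\|\Psi-[\Phi]\|_h\le\delta .
\]

\begin{prop}\label{step}
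There is $C_1\ge1$ with the following property. Let $N$ be large, and put $F=f^{3N}$. Then let $\eta$ be small, $h$ large and $\varepsilon$ small, in this order. There is a map $\mf s\mapsto\mf s'$ from states with $\xi\in O_{4\eta}$ and $\tn\Phi^+_h\le\varepsilon$ to states, such that the following holds with $e=\xi'-F(\xi)$.
\begin{enumerate}[i.]
\item $|e|\le C_N\tn\Phi_h$ and $\tn{\Phi'}^+_h\le\frac12\tn\Phi^+_h$.
\item Take two such states with characters in $O_{3\eta}$, nearby normal pairs and $\tn\Phi_h^+\le v$. Denote their distances by $\Delta\xi$, $\Delta w$ (in $C^{m+2}$) and $\Delta\Phi$ (in $\tn\cdot_h$). Then
\begin{align*}
\Delta e&\le C_N(\Delta\Phi+v\Delta\xi),\\
\Delta w'&\le C_1\Delta w+C_N(\Delta\xi+\Delta\Phi),\\
\Delta\Phi'&\le\tfrac12\Delta\Phi+C_Nv(\Delta\xi+\Delta w).
\end{align*}
\item If $\mf s'$ is zero-free, so is $\mf s$.
\end{enumerate}
\end{prop}

\begin{proof}
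Constants $C$ are independent of $N$ and $h$, while $C_N$ may depend on $N$. Put $L=|\tau^N(a)|$ and $\ell=\lfloor L/50\rfloor$. We estimate the one-particle objects at \emph{base states}, meaning those with $\xi\in\Lambda$ and $\Phi=0$. These objects depend analytically on the state, with bounds depending only on $N$. The estimates therefore persist, with doubled constants, for small $\eta$ and $\varepsilon$.

\medskip\noindent\emph{Step 1: absorbing the local quadratic part.}
Let $\Pi$ be the Fourier transform of the quadratic kernel of $\Phi$. For $|x-y|\le\ell$, let $\Pi_\loc(x,y;\nu)$ be the conditional expectation of
\[
\Pi(x,y;0)+\nu\,\partial_\nu\Pi(x,y;0),
\]
with respect to the invariant measure on $\Omega$, given the letters within distance $\ell$ of $\{x,y\}$. Put $\Pi_\loc(x,y;\nu)=0$ otherwise.

There is a local symbol $\alpha$, linear in $\Pi_\loc$, such that
\[
\widetilde D=D+\Pi_\loc+D\alpha+\alpha^\T D
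\]
is tridiagonal. Indeed, the entry $\alpha(x+j-1,x)$ affects $D\alpha$ only in column $x$ and rows $x+j-2,\dots,x+j$. Since $D(x+j,x+j-1)\ne0$, it can be chosen to cancel the entry in row $x+j$. Do this successively for $j=\ell,\dots,2$. Set
\[
\widehat\Pi=(1+\alpha^\T)^{-1}\widetilde D(1+\alpha)^{-1}-D .
\]
Then $\widehat\Pi-\Pi_\loc$ is of second order in $\Pi_\loc$.

Write $\widetilde D$ in terms of matrices $\widetilde A_x(\nu)$, assigning the change of the diagonal entry at $x$ to the bond $(x-1,x)$. Each $\widetilde A_x$ depends only on the letters within distance $3\ell$ of $x$. Since $\widetilde D-D$ is small and is real at $\nu=0$, \eqref{im} holds for $\widetilde D$ too.

\medskip\noindent\emph{Step 2: the new transfer matrices.}
Up to a shift, $\omega=\tau^N(\omega')$ with $\omega'\in\Omega$. Denote the cut sites by $x_X$, $X\in\Z$. They are determined by the letters within distance $CL$, because the cuts of $\tau$ are exactly the midpoints of the words $aa$. Both blocks $\tau^N(c)$ begin and end with $\tau^{N-1}(a)$, whose length exceeds $3\ell$. Therefore the product $B_c(\nu)$ of the $\widetilde A_x(\nu)$ over a block depends only on the letter $c$ of that block.

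Choose $g\in SL(2,\R)$ so that $A'_c=g^{-1}B_c(0)g$ is a normal pair. Define $w'$ and $\theta>0$ by
\[
g^{-1}B_c(\theta\nu)g=A'_c\exp(\J w'_c(\nu)),\qquad\tr(W'_a+W'_b)=\kappa .
\]
Let $D'$ be the corresponding tridiagonal symbol over $\omega'$. The error $e$ is independent of $w$, is analytic, and vanishes at $\Phi=0$. This gives the first bound in i.

For $x_X\le x<x_{X+1}$ put $T_x(\nu)=\widetilde A_x(\nu)\cdots\widetilde A_{x_X+1}(\nu)g$ and $T_x=T_x(0)$. At a base state $\theta=\kappa/\lambda_N(W)$. By Lemma \ref{blocks}, with the sum taken over one block,
\begin{equation}\label{scale}
\theta\sum_x\|T_x\|^2\asymp1,\qquad L\theta\to0,\qquad\theta\max_x\|T_x\|^2\to0,\qquad\theta^{-1}\le CL^{2\sigma+1},
\end{equation}
as $N\to\infty$. The constants in the first relation do not depend on $\kappa$. Moreover,
\begin{equation}\label{dyson}
T_x(\theta\nu)=T_x\prod_{x_X\le j<x}\exp\big(\J T_j^\T w_{\omega_{j+1}}(\theta\nu)T_j\big),
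\end{equation}
with later factors on the left. The norms of the exponents in $C^{m+3}[-3,3]$ sum to $O(\kappa)$. So the product is $1+O(\kappa)$, and its logarithm is the sum of the exponents up to $O(\kappa^2)$. Over a whole block this gives
\[
W'=\theta W^{(N)}\ge2\kappa/C_0,\qquad\|\partial_\nu^2w'\|_{C^{m+1}}\le C(\kappa^2+\theta\kappa^{3/2})\le\tfrac12\kappa^{3/2},
\]
for $\kappa$ small and $N$ large. Hence $w'$ satisfies \eqref{state}, also near base states.

\medskip\noindent\emph{Step 3: interpolation.}
In this step fine objects are evaluated at frequency $\theta\nu$ and coarse ones at $\nu$. We extend a coarse sequence $u'$ to the fine lattice by spreading its source over each block. Put $\phi'=D'u'$, and let $y'_X$ be the vectors in \eqref{rec} for $u'$. On the block $x_X\le x<x_{X+1}$ define
\[
b_x=T_x(\theta\nu)^\T e_1,\qquad\Theta=\sum_xb_xb_x^\T,\qquad\phi_x=\phi'_X\,b_x^\T\Theta^{-1}e_1,
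\]
\begin{equation}\label{interp}
y_x=T_x(\theta\nu)\Big(y'_X-\J\sum_{x_X\le j<x}\phi_jb_j\Big).
\end{equation}
At a base state and $\nu=0$, the matrix $\Theta$ is $W^{(N)}_c$ for $W_a=W_b=e_1e_1^\T$. Lemma \ref{blocks}-i, used at $j=2$ and $j=N$, shows that it is comparable to $\theta^{-1}$ times the identity. By \eqref{dyson}, $\Theta^{-1}=O(\theta)$ in $C^{m+3}$.

We have $T_x(\theta\nu)^{-1}e_2=\J b_x$ and $\J\sum_x\phi_xb_x=\phi'_Xe_2$. Hence $y_x$ satisfies \eqref{rec} for $\widetilde D$, including across the cuts. Let $Pu'$ be the sequence of first coordinates of $y_x$, and write $\phi=K\phi'$. Then
\[
\widetilde DP=KD'.
\]
Both $y_x$ and $\phi_x$ are linear forms in $u'_{X-1},u'_X,u'_{X+1}$. At a base state their coefficients satisfy, in $C^{m+3}$,
\begin{equation}\label{ybound}
y_x=T_xz_x,\qquad z_x=O(1),\qquad y_{x+1}-A_{\omega_{x+1}}y_x=O(\theta\|T_x\|).
\end{equation}

The solutions of $\widetilde Du=0$ are the sequences $Pu'$ with $D'u'=0$. For these, $(Pu')_x=b_x^\T y'_X$, and so $K^\T Pu'=u'$. Each column of $1-KP^\T$ is therefore finitely supported and annihilates all solutions. Solving \eqref{rec} from the left with such a column as source gives a finitely supported sequence. We obtain a $CL$-local symbol $G$ with $\widetilde DG=1-KP^\T$. Consequently,
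\begin{equation}\label{split}
\widetilde D^{-1}=G+PD'^{-1}P^\T\qquad(\nu\neq0).
\end{equation}
In particular, $G$ is symmetric.

\medskip\noindent\emph{Step 4: the new interaction.}
Return to the fine frequency $\nu$, and put $\widehat P=(1+\alpha)P$. By \eqref{split},
\begin{equation}\label{cov}
\chi(D+\chi\widehat\Pi)^{-1}=\Gamma+\chi(\nu/\theta)\,\widehat PD'(\nu/\theta)^{-1}\widehat P^\T,
\end{equation}
where
\[
\Gamma=\big(\chi(\nu)-\chi(\nu/\theta)\big)(D+\chi\widehat\Pi)^{-1}+\chi(\nu/\theta)(1+\alpha)G(1+\alpha^\T).
\]
The first term is supported in $\theta/2\le|\nu|\le1$. Thus \eqref{im} gives $\tn\Gamma^+\le C_N$.

Let $\mathsf k(x,X;t)$ be the time kernel of $\chi_1(\nu)\widehat P(\theta\nu)$. Let $\LL$ denote the substitution
\begin{align*}
\psi(x,t)&=\theta^{1/2}\sum_X\int\mathsf k(x,X;\theta t-t')\,\psi'(X,t')\,dt',\\
\bar\psi(x,t)&=\theta^{1/2}\sum_X\int\mathsf k(x,X;t'-\theta t)\,\bar\psi'(X,t')\,dt'.
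\end{align*}
If $\psi'$ has covariance $\chi D'^{-1}$, then $\psi$ has the second covariance in \eqref{cov}. Define
\begin{equation}\label{new}
\Phi'=\LL\,\W(\Gamma,\Phi-\chi_1\widehat\Pi).
\end{equation}

\medskip\noindent\emph{Step 5: contraction.}
We measure a polynomial in the coarse fields by the $L^1$ norm of its kernel, with a weight $(1+|t'-\theta t|)^m$ for each field, where $t$ is a fine reference time. By \eqref{scale} and \eqref{ybound}, each substituted field has norm at most $C\theta^{1/2}\|T_x\|\le\frac18$ for large $N$.

Let $\Phi^R$ be $R$-local, and cut each kernel $\mathsf k$ into unit time intervals. A term whose pieces lie at distances at most $j_1,\dots,j_{2k}\geq1$ is $C(1+R/L)\max_ij_i$-local on the coarse lattice. Confining one coarse argument to $\{X\}\times[0,1)$ costs the fine volume $CL/\theta$. The smallness of the substituted fields pays for doubling $h$. Thus
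\begin{equation}\label{crude}
\tn{\LL\Phi^R}_h\le CL\theta^{-1}(1+R/L)^m\|\Phi^R\|_{h/2}.
\end{equation}
In particular, $\LL$ maps $\tn\cdot_{h/2}$ to $\tn\cdot_h$ with norm at most $C_N$. We claim that
\begin{equation}\label{linear}
\tn{\LL(\Phi-\chi_1\Pi_\loc)}_h\le C\big(L\theta+L^{1-m}\theta^{-1}\big)\tn\Phi_h .
\end{equation}
With $\LL$ held fixed, the left side is the norm of a linear function of $\Phi$. So we may treat each piece $\Phi^R$ separately.

\smallskip\noindent(a) \emph{Quadratic terms with $R\le\ell$.} An $\ell$-local symbol $\Pi$ is sent by $\LL$ to the $O(1)$-local symbol $\chi_1(\nu)^2(\widehat P^\T\Pi\widehat P)(\theta\nu)$. By the Schur test and $\sum_x\|T_x\|^2\le C/\theta$, its norm is at most
\begin{equation}\label{quad}
C\theta^{-1}\|\Pi(\theta\,\cdot)\|.
\end{equation}
The conditional expectation in Step 1 does not change a piece with $R\le\ell$. After the subtraction only its Taylor remainder is left, and at frequency $\theta\nu$ this gains a factor $C(\theta R)^2$. The contribution is at most $C\theta R^2\|\Phi^R\|_h$.

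\smallskip\noindent(b) \emph{Terms with $R>\ell$.} By \eqref{crude}, these contribute at most $CL^{1-m}\theta^{-1}R^m\|\Phi^R\|_h$. Their part of $\Pi_\loc$ has at most $2\ell+1$ entries in each row. By \eqref{quad} it contributes at most $C\theta^{-1}L(1+\theta R)\|\Phi^R\|_h$, which obeys the same bound.

\smallskip\noindent(c) \emph{Terms of degree at least four with $R\le\ell$.} At a base state, define $Y=(Y_1,Y_2)$ by the formula for $\psi$, using both coordinates of \eqref{interp}. Thus $Y_1=\psi$. By \eqref{ybound}, $Y(x,t)=\theta^{1/2}T_xZ(x,t)$, where $Z$ has norm $O(1)$. Since the fields anticommute and $\det T_x=1$,
\[
Y_1(x,t)Y_2(x,t)=\theta\,Z_1(x,t)Z_2(x,t)=O(\theta).
\]
Also $\partial_tY(x,t)$ and $Y(x+1,t)-A_{\omega_{x+1}}Y(x,t)$ are $O(\theta)$. If $(x',t')$ is within distance $R$ of $(x,t)$, Lemma \ref{blocks}-iii therefore gives
\[
\psi(x',t')=c_1Y_1(x,t)+c_2Y_2(x,t)+O(\theta R^{\sigma+1}),\qquad|c_i|\le CR^\sigma .
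\]
Since $Y_1^2=0$, we conclude that
\begin{equation}\label{pauli}
\psi(x,t)\psi(x',t')=O(\theta R^{\sigma+1}).
\end{equation}
The same holds for $\bar\psi$. Every monomial of degree at least four contains one pair of each kind, and its other fields have norm at most one. The result has bounded spatial range on the coarse lattice, so the volume factor is again $CL/\theta$. The contribution is at most $CL\theta R^{2\sigma+2}\|\Phi^R\|_h$.

\smallskip
This proves \eqref{linear}. We used only the bounds on $\widehat P$, on single fields and on the pairs \eqref{pauli}, and these persist near base states. By \eqref{scale} and $m>2\sigma+2$, the factor in \eqref{linear} is at most $\frac18$ for large $N$. Lemma \ref{gauss} and \eqref{crude} now give
\begin{equation}\label{contr}
\tn{\Phi'}_h\le\Big(\tfrac18+C_N\big(h^{-2}+\tn\Phi_h\big)\Big)\tn\Phi_h\le\tfrac14\tn\Phi_h
\end{equation}
for $h$ large and $\varepsilon$ small. The same proof works with $m+1$. This proves i.

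\medskip\noindent\emph{Step 6: proof of ii.}
It suffices to bound derivatives along the segment joining the two states. First hold $\theta$ fixed. Then all objects above are holomorphic in $(\xi,w,\Phi)$, and \eqref{contr} persists on a complex neighborhood whose size depends only on $N$. Since $e$ and $\Phi'$ vanish at $\Phi=0$, Cauchy's estimates give the first and third inequalities, with $\frac13$ in place of $\frac12$ if $\varepsilon$ is small.

The number $\theta$ is a Lipschitz function of the state. A derivative in $\theta$ acts on scalar factors, on $\chi(\nu/\theta)$, on functions of $\theta\nu$, and on the time differences $\theta(t_i-t_1)$ within a monomial. It costs at most one derivative in $\nu$ or one factor $R$, that is, one unit of $m$. The factor $2k$ from the product rule is absorbed by the smallness of the substituted fields. Hence $\tn{\partial_\theta\Phi'}_h\le C_N\tn\Phi_h^+$ and $\|\partial_\theta w'\|_{C^{m+2}}\le C_N$. This completes the third inequality.

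It remains to see that $C_1$ does not depend on $N$. At a base state, a change $\Delta w$ changes $\theta$ by $O(\theta\Delta w)$. Since $w(0)=0$, it changes $w(\theta\,\cdot)$ by $O(\theta\Delta w)$ in $C^{m+2}$. By \eqref{scale} and \eqref{dyson}, it changes $w'$ by $O(\Delta w)$.

\medskip\noindent\emph{Step 7: proof of iii.}
The objects $D,\alpha,\widetilde D,P,K,G$ are local. So they are defined on large rings, and the identities between them hold there. Define $\widehat\Pi$ and $\Gamma$ on the ring by the same formulas. The coarse torus is $\mathsf R_{k-N}\times\R/\theta\beta\Z$. By \eqref{cov} and the addition rule for Gaussian integrals,
\[
\int e^{-\Psi}dP_{\chi D^{-1}}=\prod_\nu\det(1+\chi\widehat\Pi D^{-1})\int\LL\big(\Gamma*e^{-\Psi+\chi_1\widehat\Pi}\big)\,dP_{\chi D'^{-1}} .
\]
No determinant vanishes. For $|\nu|\le\frac12$ this follows from \eqref{im} for $\widetilde D$, since $\nu\ne0$. For $|\nu|\geq\frac12$ it follows from the smallness of $\widehat\Pi$. By Lemma \ref{gauss}, the integrand on the right is a nonzero multiple of $e^{-\Psi'}$, where $\Psi'=\LL\W(\Gamma,\Psi-\chi_1\widehat\Pi)$.

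Formula \eqref{new} is built from Neumann series, the series for $\W$, and decompositions into local pieces. All of these converge in plain norms, uniformly in the torus. Each of their terms is local, and for a local term the computation on a large torus is the transplant of the computation on $\Z\times\R$. Therefore $\|\Psi-[\Phi]\|_h\le\delta$ implies $\|\Psi'-[\Phi']\|_h\le C_N\delta+o(1)$. This proves iii.
\end{proof}

\subsubsection{Plateaus}

\begin{lem}\label{last}
Let $\mathcal C\subset\overline{O_{\eta_0}}\setminus K^+$ be compact. For $h$ large and $\varepsilon$ small, every state with $\xi\in\mathcal C$ and $\tn\Phi_h\le\varepsilon$ is zero-free.
\end{lem}

\begin{proof}
The operator $D(\nu)$ is uniformly invertible, by (T3) for small $\nu$ and by \eqref{im} otherwise. So $\tn{\chi D^{-1}}$ is uniformly bounded. A local approximate inverse can be transplanted, which gives a uniform bound on large tori. Apply Lemma \ref{gauss} with $\Gamma=\chi D^{-1}$, and set the remaining fields to zero.
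\end{proof}

Call a real point $(\mu,U)$ \emph{regular} if there is $\delta>0$ such that
\[
Z=\operatorname{Tr}e^{-\beta\mathbf H_k(\mu',U')}\ne0
\]
for all large $k,\beta$ and all complex $\mu',U'$ with $|\mu'-\mu|,|U'-U|<2\delta$. The next lemma uses the zeros of $Z$ in the fugacity, as in \cite{YL}.

\begin{lem}\label{plateau}
Near a regular point, $\rho_{U'}(\mu')$ is constant in both variables. For each large $k$, the particle number of the ground states is also constant there, on a neighborhood independent of $k$.
\end{lem}

\begin{proof}
The function $Z$ is a polynomial of degree $|\mathsf R_k|$ in $z=e^{\beta\mu'}$. If $\beta>\pi/\delta$, it has no zeros in the annulus $e^{\beta(\mu-\delta)}<|z|<e^{\beta(\mu+\delta)}$. The number $n$ of zeros in the inner disc is independent of $U'$. For real $|\mu'-\mu|<\delta/2$,
\[
\beta^{-1}\partial_{\mu'}\log Z=\sum_i\frac z{z-z_i}=n+O\big(|\mathsf R_k|e^{-\beta\delta/2}\big).
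\]
Let $\beta\to\infty$ along a sequence on which $n$ is constant. We find that the ground state energy is affine in $\mu'$ with slope $-n$. A ground state with $n'$ particles gives a supporting line of slope $-n'$, so $n'=n$. Now let $k\to\infty$.
\end{proof}

\subsubsection{Iteration}

Choose continuous vector fields $e^u,e^s,e^c$ on $O_{\eta_0}$ that span the bundles in (T2), normalized by $|e^u|=|e^s|=1$ and $dI(e^c)=1$. Write $(d^u,d^s,d^c)$ for the coordinates of a vector $d$ at a given base point, and $|d|$ for the largest of their moduli. Fix $N$ so large that the multipliers of $F$ along $e^u$ and $e^s$, extended continuously near $\Lambda$, satisfy $|\lambda^u|\ge4C_1$ and $|\lambda^s|\le\frac14$.

Next fix $\eta$ and $r_0<\eta$ so small that, for $y\in O_{3\eta}$ and $|d|\le r_0$,
\begin{equation}\label{lin}
\begin{split}
|F(y+d)-F(y)-(\lambda^u(y)d^u,\lambda^s(y)d^s,d^c)|&\le|d|/100,\\
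|I(y+d)-I(y)-d^c|&\le|d|/100 .
\end{split}
\end{equation}
In the first line the image is written in coordinates at any point $y'$ close to $F(y)$. The number $1/100$ can be replaced by $o(1)$ as $y$ approaches $\bigcup_V\Lambda_V$, $y'\to F(y)$ and $d\to0$. The \emph{unstable cone} is the set $\max(|d^s|,|d^c|)\le|d^u|/10$.

\begin{lem}\label{exit}
There is $\delta_1>0$ with the following property. Suppose $\xi_0\in O_{\delta_1}$ and $|\xi_{n+1}-F(\xi_n)|\le\delta_12^{-n}$ for as long as the sequence remains in $O_{3\eta}$. Then either the sequence stays in $O_\eta$, or it leaves $O_{3\eta}$, and its first point outside is at distance at least $\delta_1$ from $K^+$.
\end{lem}

\begin{proof}
Take counterexamples with $\delta_1\to0$. In each, choose the first point outside $O_{3\eta}$ if there is one, and otherwise any point outside $O_\eta$. Since $\Lambda$ is invariant, the indices of these points tend to infinity. A limit of these points lies on $S_{V_0(E_*)}$ and has bounded backward orbit. It also has bounded forward orbit, because either $K^+$ is closed or the sequences remain in $O_{3\eta}$. So it lies in $\Lambda$ but not in $O_\eta$, which is absurd.
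\end{proof}

By (T4) we can choose a large $N_0$ and then a short compact interval $\Delta$ around $E_*$ with the following properties. Its endpoints lie outside $\Sigma_0$. The arc
\[
\xi_0(\mu)=f^{3N_0}(\gamma(\mu)),\qquad\mu\in\Delta,
\]
lies in $O_{\delta_1/2}$. Its tangents are so close to $e^u$ that its chords lie well inside the unstable cone. The same is true of its projections to nearby surfaces $S_V$ along the gradient lines of $I$. Now fix $h$ as required by Proposition \ref{step}, and by Lemma \ref{last} for $\mathcal C=\{\xi\in\overline{O_{\eta_0}}:\operatorname{dist}(\xi,K^+)\ge\delta_1\}$. From here on constants may depend on all these choices, and $|U|$ is small.

\begin{lem}\label{first}
For $\mu\in\Delta$ there is a state $\mf s_0(\mu,U)$ with character $\xi_0(\mu)$ and $\tn{\Phi_0}_h^+\le C|U|$. It is continuous in $(\mu,U)$ for the distances of Proposition \ref{step}-ii. At fixed $U$ we have $\Delta w_0\le C\Delta\mu$ and $\Delta\Phi_0\le C|U|\Delta\mu$. If $\mf s_0(\mu,U)$ is zero-free, then $(\mu,U)$ is regular.
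\end{lem}

\begin{proof}
Put $D=H_\omega-\mu-i\nu$. Let $\Phi_{\mathbf P}$ be obtained by normal ordering $\sum_x\mathbf P_x$, replacing operators by fields, and integrating over time. Up to a nonzero factor, the partition function at $(\mu',U')$ is
\[
\int\exp\Big(-U'\Phi_{\mathbf P}+(\mu'-\mu)\sum_x\int\bar\psi\psi\,dt\Big)dP_{D^{-1}},
\]
with equal-time contractions taken at $t=0^-$ \cite{Sal,PS}.

The symbol of $\Gamma_\circ$ is $(-i\nu)^{-1}$ up to rapidly decaying terms. Expanding in powers of $H_\omega-\mu$ for large $\nu$, we see that $(1-\chi)D^{-1}-\Gamma_\circ$ is a covariance of finite norm. By Lemma \ref{gauss}, integrating out $(1-\chi)D^{-1}$ leaves an interaction of norm $O(U)$, for any prescribed value of $h$.

Now apply Steps 2--4 of Proposition \ref{step} to the forms \eqref{bare}, with $N_0$ in place of $N$ and with $\Pi_\loc=\alpha=0$. By \eqref{var}, their matrices $W_c$ are positive definite. In \eqref{dyson} the linear parts of the exponents have total norm $O(\kappa)$, by the normalization of $\theta$. The remaining parts have total norm $O(\theta)$, and $\theta\to0$ as $N_0\to\infty$. With Lemma \ref{blocks}-i this gives \eqref{state} and the invertibility of $\Theta$. No contraction is needed here, since we may start from a larger $h$. The remaining claims follow from Steps 6 and 7, with $\mu'-\mu$ and $U'-U$ included in the complex perturbation $\Psi$.
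\end{proof}

Iterate Proposition \ref{step} from $\mf s_0(\mu,U)$ for as long as the character stays in $O_{3\eta}$. The resulting states satisfy
\begin{equation}\label{pseudo}
\tn{\Phi_n}^+_h\le C|U|2^{-n},\qquad\xi_{n+1}=F(\xi_n)+e_n,\qquad|e_n|\le C|U|2^{-n}.
\end{equation}
Let $B_U$ be the set of $\mu\in\Delta$ for which the iteration never stops. By Lemma \ref{exit} these orbits stay in $O_\eta$. Hence $\{(\mu,U):\mu\in B_U\}$ is closed, and $B_0=\Sigma_0\cap\Delta$. It follows that for small $U$ all the sets $B_U$ lie in one compact interval $\Delta_0$ interior to $\Delta$.

If the iteration stops, its last state is zero-free by Lemmas \ref{exit} and \ref{last}. Proposition \ref{step}-iii and Lemma \ref{first} then give
\begin{equation}\label{reg}
(\mu,U)\text{ is regular for every }\mu\in\Delta\setminus B_U.
\end{equation}

\begin{lem}\label{cone}
Let $\mu\ne\mu'$, and suppose $d_j=\xi_j(\mu',U)-\xi_j(\mu,U)$ is defined for $j\le n$, with $|d_j|\le r_0$ for $j<n$. Then these vectors lie in the unstable cone, and for $j<n$,
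\[
|d_{j+1}|\ge3|d_j|,\qquad\Delta e_j\le C|U|^{1/2}2^{-j}|d_j| .
\]
\end{lem}

\begin{proof}
We prove by induction that $d_j$ lies in the cone and that
\[
\Delta w_j\le C_2|d_j|,\qquad\Delta\Phi_j\le|U|^{1/2}2^{-j}|d_j|,
\]
where $C_2$ is a large constant. For $j=0$ this is Lemma \ref{first}. Given the claim for $j$, Proposition \ref{step}-ii yields the bound on $\Delta e_j$. By \eqref{lin}, $d_{j+1}$ lies in the cone and $|d_{j+1}|\ge3C_1|d_j|$. The other two inequalities of Proposition \ref{step}-ii give
\[
\Delta w_{j+1}\le(C_1C_2+C)|d_j|,\qquad\Delta\Phi_{j+1}\le\big(\tfrac12|U|^{1/2}+C(1+C_2)|U|\big)2^{-j}|d_j| .
\]
These close the induction for $C_2$ large and $U$ small.
\end{proof}

\begin{lem}\label{match}
Let $\epsilon\ge|U|$ be small. Let $y_n\in O_\eta$ satisfy $|y_{n+1}-F(y_n)|\le\epsilon2^{-n}$, with $y_0$ within $\epsilon$ of $\xi_0(\Delta_0)$. Then exactly one $\mu\in B_U$ satisfies
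\[
\sup_n|\xi_n(\mu,U)-y_n|\le r_0/10,
\]
and for this $\mu$ the supremum is at most $C\epsilon$.
\end{lem}

\begin{proof}
Uniqueness follows from Lemma \ref{cone}. For existence put $d_n=\xi_n(\mu,U)-y_n$ and $r=C_3\epsilon$, with $C_3$ large. We construct nested compact intervals. On the $n$th interval, $|d_j|\le r$ for $j\le n$, and $d_n^u$ takes every value in $[-r,r]$.

The cone condition on $\xi_0$ gives the initial interval, on which moreover $|d_0^s|,|d_0^c|\le r/8$. Along either sequence $I$ changes by at most $C\epsilon$ in total. So $|I(\xi_n)-I(y_n)|\le r/4$ on this interval for as long as $\xi_n$ is defined.

On the $n$th interval, \eqref{lin} gives $|d^s_{n+1}|\le r$ and $|d^c_{n+1}|\le2r$, while $d^u_{n+1}$ covers $[-r,r]$. Restrict to a subinterval on which its range is exactly $[-r,r]$. There the second line of \eqref{lin} gives $|d^c_{n+1}|\le r$. This completes the induction, and we take a point in the intersection.
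\end{proof}

\subsubsection{Proof of i and ii}

For $E\in B_0$, apply Lemma \ref{match} to $y_n=\xi_n(E,0)$, and call the resulting point $\mu_U(E)\in B_U$. Conversely, for $\mu\in B_U$, apply the lemma for the noninteracting iteration to $y_n=\xi_n(\mu,U)$. By uniqueness the two maps are inverse to each other. Uniqueness and closedness also show that $\mu_U(E)$ is jointly continuous. We have $|\mu_U(E)-E|\le C|U|$. Since $\mu_U$ is injective for every $U$ and $\mu_0$ is the identity, $\mu_U$ is increasing.

Cover $\Sigma_0$ by finitely many intervals $\Delta$. Their endpoints lie in gaps, so we may shrink them to be disjoint. This defines $\mu_U$ on all of $\Sigma_0$, with one $U_0$.

On a bounded set of $\mu$ outside these intervals, $H_\omega-\mu$ is uniformly invertible. There Lemma \ref{gauss} applies directly to the full covariance, so $(\mu,U)$ is regular for small $U$. For large $|\mu|$ the ground state is empty or full. Indeed, after subtracting its vacuum value, $\mathbf P_x$ is bounded below by $-C\sum_{|j|\le R_0}\mathbf n_{x+j}$, and similarly for holes. With \eqref{reg} and Lemma \ref{plateau}, we conclude that $\rho_U(\mu)$ is locally constant in $(\mu,U)$ outside the set $\{(\mu_U(E),U):E\in\Sigma_0\}$.

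Let $(E,E')$ be a gap of $\Sigma_0$. The region $\mu_U(E)<\mu<\mu_U(E')$, $|U|\le U_0$, is connected. The density therefore equals $\mathcal N(E)$ throughout it. The two unbounded gaps are treated in the same way. These values are dense in $[0,1]$ and $\rho_U$ is monotone, so $\rho_U$ is continuous and $\rho_U\circ\mu_U=\mathcal N$. Since $\Sigma_0$ is the support of $d\mathcal N$, we get $\Sigma_U=\mu_U(\Sigma_0)$. This proves i. Statement ii follows from Lemma \ref{plateau} and compactness. \qed

\subsection{Proof of Theorem \ref{thm2}}

\subsubsection{Proof of i}

We work in one interval $\Delta$. For $\mu\in B_U$ put
\[
V_U(\mu)=\lim_{n\to\infty}I(\xi_n(\mu,U)).
\]
By \eqref{pseudo} the convergence is uniform. So $V_U(\mu)$ is jointly continuous, and $V_U(\mu_U(E))=V_0(E)+O(U)$.

Fix $\mu_*\in B_U$ and put $V=V_U(\mu_*)$. Let $\gamma_*\subset S_V$ be the projection of the arc $\xi_0(\Delta)$ along the gradient lines of $I$. It passes within $C|U|$ of $\xi_0(\mu_*)$, and its chords lie in the unstable cone. Lemmas \ref{cone} and \ref{match} therefore hold, with the same proofs, for the $F$-orbits starting on $\gamma_*$. Matching in both directions, as above, gives a homeomorphism $\zeta$ from a neighborhood of $\mu_*$ in $B_U$ onto a neighborhood of $\zeta(\mu_*)$ in $\gamma_*\cap K^+$. Matched orbits stay within $C|U|$ of each other.

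Tangent vectors to $\gamma_*$ at points of $K^+$ are expanded, so $\gamma_*$ is transversal to the stable manifolds. By (T2), $\gamma_*\cap K^+$ has local dimension $d(V)$. It thus suffices to show that $\zeta$ and $\zeta^{-1}$ are H\"older, with exponents tending to one as the neighborhood shrinks.

Given $\epsilon>0$, choose $n_0$ and a neighborhood of $\mu_*$ on which $|e_n|\le\epsilon$ and $|I(\xi_n)-V|\le\epsilon$ for $n\ge n_0$. Put
\[
M_n=\sup_{j\ge n}|\xi_j(\mu,U)-F^j(\zeta(\mu))|.
\]
Use \eqref{lin} forwards for the stable coordinate, backwards for the unstable coordinate, and through $I$ for the central one. This gives $M_{n+1}\le M_n/3+C\epsilon$ for $n\geq n_0$. Hence $M_n\le C\epsilon$ for all large $n$, uniformly on the neighborhood. Also, by compactness, $F^j(\zeta(\mu))$ approaches $\Lambda_V$ uniformly.

For $\mu\ne\mu'$ in this neighborhood put
\[
d_j=\xi_j(\mu',U)-\xi_j(\mu,U),\qquad d_j^*=F^j(\zeta(\mu'))-F^j(\zeta(\mu)).
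\]
Let $n$ be the first time at which $|d_n|$ exceeds a fixed small multiple of $r_0$. Since $U$ is small, $|d_n|\asymp|d_n^*|\asymp1$. By Lemma \ref{cone}, $|d_j|,|d_j^*|\le C3^{j-n}$ for $j\le n$. Now use the refined form of \eqref{lin} and the bound on $\Delta e_j$. For all but $O_\epsilon(1)$ indices $j<n$, both $|d_{j+1}|/|d_j|$ and $|d^*_{j+1}|/|d^*_j|$ differ from $|\lambda^u(F^j(\zeta(\mu)))|$ by $o(1)$, where $o(1)$ tends to zero with $\epsilon$. Therefore
\[
\big|\log|d_0^*|-\log|d_0|\big|\le o(1)\,n+O_\epsilon(1).
\]
Here $|d_0|\asymp|\mu-\mu'|$ and $|d_0^*|\asymp|\zeta(\mu)-\zeta(\mu')|$, and both are at most $C3^{-n}$. This is the required H\"older estimate. \qed

\subsubsection{Proof of ii}

By i and compactness,
\[
\hdim\Sigma_U=\max_{E\in\Sigma_0}d\big(V_U(\mu_U(E))\big).
\]
The function being maximized is jointly continuous and takes values in $(0,1)$. So the dimension is continuous in $U$ and lies in $(0,1)$. The continuous function $\rho_U$ is locally constant outside the null set $\Sigma_U$, and is therefore singular continuous. \qed

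\section{Concluding remarks and open problems}

At a fixed modulation, Theorem \ref{thm1} shows that the staircase undergoes no transition at $U=0$. Weak attraction closes no plateau, and weak repulsion creates none. Our $U_0$ depends on $(\mf p,\mf q)$, however, and the proof gives no uniform bound as $(\mf p,\mf q)\to(1,0)$. In that limit the gain in Minkowski's inequality disappears. The transition predicted in \cite{VMG1,VMG2} may still occur at an attraction that tends to zero with the modulation.

We have not treated the exceptional parameters at which \eqref{hyp} fails. At those parameters the noninteracting spectrum has dimension one, attained at an endpoint \cite{Y}.

\begin{conj}
Theorem \ref{thm1} holds for all $(\mf p,\mf q)\ne(1,0)$ with $\mf p>0$.
\end{conj}

The absence of spin is essential in \eqref{pauli}. Two fermions of opposite spin can occupy the same solution, and our argument gives no contraction for the Hubbard interaction. Some restriction on $U$ should be necessary as well. For the strongly modulated Heisenberg chain in zero field, \cite{Hida,Vie} predict the energy scale $\exp(-c\log^2L)$ at length $L$. This suggests the following.

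\begin{conj}
For the antiferromagnetic Heisenberg chain with strongly modulated Fibonacci couplings, the set of magnetic fields at which the magnetization increases has local Hausdorff dimension zero at zero field.
\end{conj}

\end{document}
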